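# Feigenbaum–Coullet–Tresser universality for all real critical exponents $\ell\ge 8$

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove hyperbolicity and global convergence of renormalization for real analytic unimodal maps $\varphi(|x|^\ell)$, for every real exponent $\ell\ge 8$ and all bounded combinatorics. We deduce the Feigenbaum scaling law in the family $|x|^\ell+c$. The main tool is a substitute for the infinitesimal Teichmüller metric which is not expanded by pull-back under a non-integer power. The proof is neither perturbative nor computer-assisted.

## 1. Introduction

1.1. *Universality and the order of the critical point.* Sullivan [S], McMullen [McM] and Lyubich [L1] explained the universal geometry of unimodal maps by showing that renormalization has a hyperbolic horseshoe. Their arguments need the map to be holomorphic at the critical point, so its order $\ell$ must be an even integer. Experiments show no such restriction, and the same picture is expected for every real $\ell>1$ (see [L1, §1.6]). In this paper we establish it on the whole half-line $\ell\ge8$, for all combinatorics of bounded type.

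1.2. *Statement of the results.* A *unimodal map of exponent $\ell$* is a self-map of $[-1,1]$ of the form
$$f(x)=\varphi(|x|^\ell),$$
where $\varphi$ is real analytic on $[0,1]$, $\varphi'>0$ and $\varphi(1)=1$. It is *renormalizable* with period $p\ge2$ if $f^p$ has a fixed point $\lambda$, $0<|\lambda|<1$, such that
$$Rf(x)=\lambda^{-1}f^p(\lambda x)$$
is again such a map, and the intervals $f^i[-|\lambda|,|\lambda|]$, $0\le i<p$, have disjoint interiors. We take $p$, and then $|\lambda|$, minimal. The order of these intervals on the line is the *type* of $f$.

Fix a finite set $\mathcal S$ of types. A *tower* is a bi-infinite orbit $f_{n+1}=Rf_n$, with types in $\mathcal S$, whose diffeomorphisms $\varphi_n$ are uniformly bounded on a common complex neighborhood of $[0,1]$ and have derivatives bounded away from zero. The maps occurring in towers form the *horseshoe* $\mathcal A$. We measure the distance between two maps by the sup-distance between their diffeomorphisms on a small complex neighborhood of $[0,1]$.

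HYPERBOLICITY THEOREM. *Let $\ell\ge 8$ be real and let $\mathcal S$ be any finite set of types.*

(i) *Each sequence in $\mathcal S^{\mathbb Z}$ is the sequence of types of exactly one tower, and the tower depends on it continuously.*

(ii) *Some iterate of $R$ is an analytic operator near $\mathcal A$. It is uniformly hyperbolic over the towers, with one-dimensional unstable direction.*

(iii) *There is $\theta=\theta(\ell,\mathcal S)<1$ with the following property. Let $f$ be any infinitely renormalizable map of exponent $\ell$ with types in $\mathcal S$, and let $(f_n)$ be a tower with the same types for $n\ge0$. Then $\|R^nf-f_n\|=O(\theta^n)$.*

UNIVERSALITY THEOREM. *Let $\ell\ge8$ be real. At every infinitely renormalizable parameter of bounded type, the family $|x|^\ell+c$ is transverse to the stable manifold. If $c_n$ is the superattracting parameter obtained by $n$-fold tuning with a fixed type $\tau$, then*
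$$c_n-c_*\sim \mathrm{const}\cdot\delta^{-n},$$
*where $c_*=\lim c_n$ and $\delta=\delta(\ell,\tau)>1$ is the expansion rate of $R$ at its fixed point of type $\tau$.*

The exponent $8$ is covered by the classical theory, so from now on $\ell>8$. We do not prove the full conjecture: non-even exponents below $8$ and unbounded combinatorics are not treated.

1.3. *Ingredients of the proofs.* For even $\ell$, the upper half-plane consists of $\ell$ sectors, each mapped by $z^\ell$ onto a half-plane. A Beltrami differential therefore pulls back with no increase in its sup-norm. This is the source of contraction in the work of Thurston [DH] and Sullivan. For other $\ell$ we can still pull back starting from either real half-axis, but the two results do not match.

We blend them over eight sectors and give the remaining weight to the mean of the differential over half-circles. The error this makes in the boundary values can be corrected by a term that is *purely imaginary* in logarithmic coordinates, so its cost is quadratic. Averaging gains a quadratic amount too, namely the variance. We compare the two in $L^2$ with respect to a class of weights which is preserved by univalent maps. For $\ell>8$ the gain is larger.

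The dissipated variance rules out bounded tangent orbits over a tower. As in [L1], hyperbolicity is then deduced from the absence of orbits staying close to a given one. Finally, we continue the horseshoe in the exponent, starting from an even value.

1.4. *Structure of the paper.* Section 2 contains the contraction estimate and involves no dynamics. Section 3 recalls the real bounds. In Section 4 we prove infinitesimal rigidity of towers. The two theorems are proved in Sections 5 and 6.

1.5. *Historical notes.* For even exponents the theory extends to unbounded combinatorics [L2], [AL], and in the quadratic case to smooth maps [dFMP]. For real exponents, Collet, Eckmann and Lanford [CEL] treated period doubling with $\ell$ close to $1$. Epstein [E] and Martens [Ma] constructed fixed and periodic points for all $\ell>1$, without uniqueness. Levin and Świątek [LŚ] studied the limit $\ell\to\infty$.

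The results closest to ours are those of Cruz and Smania [CS] and of Gorbovickis and Yampolsky [GY]. The latter prove global hyperbolicity for bounded type when $\ell$ is sufficiently close to an even integer, by perturbation from that integer.

Levin, Shen and van Strien [LSS] lifted holomorphic motions in sectors to obtain transversality at periodic parameters, for large $\ell$ under a combinatorial restriction. Smania [Sm] recently proved this transversality for all $\ell>1$. We use his theorem only for the asymptotics of $c_n$.

1.6. *Notation.* We write $\mathbb H$ for the upper half-plane, with the hyperbolic metric of curvature $-1$, and $y=\operatorname{Im}z$. All objects are symmetric under complex conjugation, and we identify conjugate points. For an interval $J$ we put $\mathbb C_J=\mathbb C\setminus(\mathbb R\setminus J)$.

## 2. Contraction for real powers

2.1. *Tame weights.* A *weight* on $\mathbb H$ is a finite measure with a positive locally Lipschitz density $w$. We call it *tame* if
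$$|\nabla\log(y^2w)|_{\rm hyp}\le4 .$$
This notion is conformally invariant, so it makes sense on strips. Sums of tame weights are tame. A tame weight satisfies a Harnack inequality, and in particular
$$w(z)\le C\,w(i)\,y^{-6}\quad\text{on bounded sets.}\tag{2.1}$$
Direct differentiation shows that $|z+i|^{-4}$ is tame, and so is $|q|$ for $q=1/((z-x_1)(z-x_2)(z-x_3))$ with distinct real $x_k$.

LEMMA 2.1. *The pull-back of a tame weight by a univalent map $\psi:\mathbb H\to\mathbb H$ is tame. In particular, tameness passes to substrips.*

*Proof.* Let $d\le1$ be the hyperbolic norm of $D\psi$. A univalent self-map $dz+a_2z^2+\dots$ of the disk satisfies Pick's inequality $|a_2|\le2d(1-d)$. Hence $|\nabla\log d|_{\rm hyp}\le2(1-d)$. The function $\rho=y^2w$ is replaced by $d^2\rho\circ\psi$, whose logarithmic gradient is at most $4d+4(1-d)$. $\square$

For a measurable Beltrami differential $\mu$ on $\mathbb H$, put
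$$N(\mu)^2=\sup\Big\{\int w|\mu|^2:\ w\text{ tame},\ \int w=1\Big\}.$$
Testing with affine images of $|z+i|^{-4}$, we see that the mean of $|\mu|^2$ is at most $CN(\mu)^2$ on hyperbolic unit balls and on half-disks centered on $\mathbb R$. By the mean value inequality,
$$\int|\mu q|\le CN(\mu)\int|q|\quad\text{for holomorphic }q.\tag{2.2}$$

2.2. *Boundary fields.* If $N(\mu)<\infty$, define a real vector field $V_\mu$ on $\mathbb R$, modulo affine fields, by
$$\operatorname{Re}\int_{\mathbb H}\mu q=-\frac\pi2\sum_xV_\mu(x)\operatorname{Res}_xq .\tag{2.3}$$
Here $q$ runs over the integrable real rational functions with real poles. If $V$ is continuous on $\overline{\mathbb H}$, real on $\mathbb R$, of at most linear growth, and $\bar\partial V=\mu$ is bounded, then $V_\mu=V|\mathbb R$ by Stokes' formula.

Let $M\subset\mathbb R$ be an infinite closed set. We call $\mu$ *trivial on $M$* if $V_\mu|M$ is affine. By (2.2) and Bers' approximation theorem [B], this holds if and only if $\operatorname{Re}\int\mu q=0$ for every symmetric integrable $q$ holomorphic in $\mathbb C\setminus M$.

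2.3. *The pull-back operator.* In the source and the target of $X=z^\ell$ we use the coordinates
$$z=e^{\pi(s+it)/\ell},\quad 0<t<\ell,\qquad X=e^{\pi(s+it)},\quad 0<t<1 .$$
Weights and Beltrami differentials will be written in these coordinates. Extend a differential $\nu$ on the target to all $t$ by $\nu(s,-t)=\overline{\nu(s,t)}$ and $\nu(s,t+2)=\nu(s,t)$. Then
$$\nu=\sum_k\nu_k(s)e^{i\pi kt},\qquad \nu_k\text{ real},\qquad \int_0^1|\nu|^2dt=\nu_0^2+\operatorname{Var}\nu,$$
where $\operatorname{Var}\nu(s)=\sum_{k\ne0}\nu_k(s)^2$.

Put $a=\pi/4$ and $\vartheta=\pi t/8$. Let $g(t)=\frac{32}{63}\sin^{10}\vartheta$ on $[0,8]$ and $g=0$ elsewhere, so that $\int g=1$. Let
$$\Phi(t)=\int_t^\infty g,\qquad \chi(t)=1-\Phi(t)-\Phi(\ell-t)=\int_0^{\ell-8}g(t-u)\,du .$$
For $k\ne0$, let $B_k$ be the real convolution operator which multiplies $e^{a\sigma s}$, $\sigma\in i\mathbb R$, by $S_k(\sigma)/a$, where
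$$S_k(\sigma)=\frac1{\sigma-4k}\prod_{j=-5}^5\frac{\sigma-j}{\sigma-4k-j}.$$
With $b=\sum_{k\ne0}B_k\nu_k$, define
$$T\nu=\Phi(t)\,\nu(s,t)+\Phi(\ell-t)\,\nu(s,t-\ell)+\chi(t)\,\nu_0(s)-i\chi'(t)\,b(s).\tag{2.4}$$

Weights move in the opposite direction, by a Markov kernel $L_0$ which preserves $s$. It replaces $t$ by

- $\operatorname{dist}(t,2\mathbb Z)$, with probability $\Phi(t)$;
- $\operatorname{dist}(\ell-t,2\mathbb Z)$, with probability $\Phi(\ell-t)$;
- a uniformly distributed point of $(0,1)$, with probability $\chi(t)$.

The last option contributes the density $\bar w(s)=\int\chi w\,dt$ to $L_0w$.

THEOREM 2.2 (Contraction). *Let $\ell>8$, $N(\nu)<\infty$, and let $w$ be tame. Then $L_0w$ is tame and*
$$\int w|T\nu|^2\le\int(L_0w)|\nu|^2-\frac17\int\bar w\operatorname{Var}\nu\,ds .\tag{2.5}$$
*In particular $N(T\nu)\le N(\nu)$. Moreover, modulo affine fields,*
$$V_{T\nu}(x)=\frac{x}{\ell|x|^\ell}\big(V_\nu(|x|^\ell)-V_\nu(0)\big).\tag{2.6}$$

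The proof takes up the rest of this section.

2.4. *The multipliers.* Let $\beta=1.28$. For $k\ge1$, let $m_k$ be the supremum of $|S_k|$ on the line $\operatorname{Re}\sigma=\beta$.

LEMMA 2.3. *We have $\sum_{k\ge1}m_k^2<0.0222$. If $\omega(s)>0$ and $|\omega'|\le2\beta a\,\omega$, then $B_{\pm k}$ has norm at most $m_k/a$ on $L^2(\omega)$.*

*Proof.* Put $u=(\operatorname{Im}\sigma)^2$. The zeros of $S_1$ are $-2,-3,-4,-5$ and its poles are $4,6,7,8,9$. Hence
$$|S_1|^2\le\frac{(u+11)(u+19)(u+28)(u+40)}{(u+7)(u+22)(u+32)(u+45)(u+59)}.$$
This fraction equals
$$\frac{u^4+98u^3+3369u^2+47812u+234080}{u^5+165u^4+10081u^3+279411u^2+3385222u+13083840}.$$
Comparing coefficients gives $m_1^2\le0.018$.

For $k\ge2$, pair the zeros $3,4,5,-3,-4,-5$ with the poles $4k-5$, $4k-4$, $4k-3$, $4k-2$, $4k-1$, $4k+5$, in this order. Each quotient has modulus at most $1$ on our line. The other five zeros are within $3.28$ of the line, and the other six poles are at distance at least $4k-\beta$. Therefore
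$$m_k^2\le\sup_u\frac{(u+3.28^2)^5}{(u+(4k-\beta)^2)^6}\le\frac{5^5/6^6}{(4k-\beta)^2-3.28^2}\le\frac{0.067}{16k(k-1)} .$$
These terms add up to less than $0.0042$.

For $k\geq1$ all poles lie to the right of the line. So $B_kF(s)$ depends only on the restriction of $F$ to $[s,\infty)$, and by Plancherel's theorem $B_k$ has norm $m_k/a$ for the weight $e^{-2\beta as}$. These two facts give the same bound for each truncated weight $e^{-2\beta as}\mathbf 1_{s>s_0}$. Since $e^{2\beta as}\omega$ is nondecreasing, $\omega$ is a superposition of such weights, with $s_0\ge-\infty$. Negative $k$ are handled by the reflection $s\mapsto-s$. $\square$

2.5. *Proof of the inequality* (2.5). First let $w$ be tame on the strip $0<t<8$. This means that
$$|\nabla\log(w\sin^2\vartheta)|\le 2a/\sin\vartheta.\tag{2.7}$$
Consequently
$$w/\Gamma\ \text{ is nonincreasing in }t,\qquad\text{where }\ \Gamma=\frac{\tan^4(\vartheta/2)}{\sin^2\vartheta}.\tag{2.8}$$
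Note that $\Gamma$ is increasing and $g\Gamma=\frac{32}{63}\sin^4\vartheta\,(1-\cos\vartheta)^4$.

Fix $s$. By (2.8), the mean of an increasing function on $(4,8)$ with respect to $gw\,dt$ is at most its mean with respect to $g\Gamma\,dt$. The symmetric statement holds on $(0,4)$. The integrals $I_n=\int_0^{\pi/2}(1+\cos\vartheta)^4\sin^n\vartheta\,d\vartheta$ are
$$I_2=\frac{21\pi}{32}+\frac{28}{15},\qquad I_3=\frac{20}7,\qquad I_4=\frac{99\pi}{256}+\frac{36}{35}.$$
So the $gw$-mean of $1/\sin\vartheta$ is at most $I_3/I_4<\beta$, and that of $\cot^2\vartheta$ is at most $I_2/I_4-1<0.752$.

Let $\omega(s)=\int gw\,dt$. Using (2.7) and $g'/g=5a\cot\vartheta$, we obtain
$$|\omega'|\le2\beta a\,\omega,\qquad \int\frac{g'^2}{g}\,w\,dt\le18.8\,a^2\omega .$$
Lemma 2.3 and the Cauchy–Schwarz inequality in $k$ now give
$$\iint\frac{g'^2}{g}\,w\,b^2\le 18.8\cdot2\cdot0.0222\int\omega\operatorname{Var}\nu\le\frac67\iint g\,w\operatorname{Var}\nu.\tag{2.9}$$

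Now let $w$ be tame on $0<t<\ell$. By Lemma 2.1, (2.9) applies to each substrip $u<t<u+8$. Integrate it over $0\le u\le\ell-8$. Since $\chi'^2/\chi\le\int(g'^2/g)(t-u)\,du$, we get
$$\iint\frac{\chi'^2}{\chi}\,w\,b^2\le\frac67\int\bar w\operatorname{Var}\nu.\tag{2.10}$$

Formula (2.4) is a convex combination of $\nu(s,t)$, $\nu(s,t-\ell)$ and $\nu_0-i(\chi'/\chi)b$. As $\nu_0$ and $b$ are real,
$$|T\nu|^2\le\Phi(t)|\nu(s,t)|^2+\Phi(\ell-t)|\nu(s,t-\ell)|^2+\chi\nu_0^2+\frac{\chi'^2}{\chi}b^2 .$$
Integrate against $w$, substitute $\nu_0^2=\int_0^1|\nu|^2dt-\operatorname{Var}\nu$, and use (2.10). This yields (2.5).

2.6. *The new weight is tame.* On the unit strip, a density $w_*$ is tame exactly when its *excess*
$$\Big(\frac{|\sin\pi t|}{\pi}\,\big|\nabla\log(w_*\sin^2\pi t)\big|-4\Big)w_*$$
is nonpositive. The excess is subadditive in $w_*$. The density $\bar w$ is tame because $|\bar w'|\le2\beta a\bar w$.

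By symmetry it remains to treat the part of $L_0w$ coming from $\Phi w$. At a given point it is a sum of eight terms, one from each interval $j<t<j+1$, $0\le j\le7$. We show that their excesses have a nonpositive sum.

For $0<t<1$, restrict $w$ first to $0<t<2$ and then to $0<t<1$. For the second inclusion, in the notation of Lemma 2.1, $d=\cos(\pi t/2)$ and $|\nabla\log d|_{\rm hyp}=1-d^2$. So the excess is at most
$$\big(-2(1-d)^2\Phi+g/\pi\big)w=\big(-8\Phi\sin^42\vartheta+g/\pi\big)w\le0 .$$

For $t>1$ put $S=\sin\vartheta$. By (2.7) the excess is at most
$$\big(\sqrt{4+H^2}-4\big)\Phi w\le(H-\sqrt{12})_+\,\Phi w,\qquad H=\frac3{4S}+\frac{g}{\pi\Phi}.$$
Let $m$ be the value of $w/\Gamma$ at the one of our eight points which lies in $(3,4)$.

- On $(1,4)$ we have $\Phi\ge\frac12$ and $H<2.3$, so the excess is negative. On $(3,4)$ we have $H<1.14$ and $\Gamma>0.233$, so the excess there is less than $-0.19\,m$.

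- On $(4,7)$ we use $\Phi\ge8gS/(11\pi)$, which follows from $\int_0^\alpha\sin^{10}\ge\frac1{11}\sin^{11}\alpha$. The excess is at most $gw\,(17-27.7S)_+/(11\pi)$. This vanishes for $t\le6$. On $(6,7)$, (2.8) gives $gw\le8.13\,S^4m$. As $S^4(17-27.7S)<0.2$, the excess is less than $0.05\,m$.

- On $(7,8)$ the restriction of $w$ is tame. So the excess is at most $gw/\pi\le8.13\,m\sin^4(\pi/8)/\pi<0.06\,m$.

The sum is negative, and $L_0w$ is tame.

2.7. *Proof of the identity* (2.6). By (2.5), $T$ is bounded from $L^2(L_0w)$ to $L^2(w)$. The three-pole differentials $q$ span the test space in (2.3), and $|q|$ is tame. So by approximation we may assume that $\nu$ is smooth, with compact support in the open strip.

Let $D=\partial_s+i\partial_t$. Let $U_k$ be bounded real solutions of $U_k'-\pi kU_k=\nu_k$, and put $U=\sum U_ke^{i\pi kt}$. Then $DU=\nu$, and $U$ is real for integer $t$.

We claim that there is a bounded function $Z$, vanishing for $t\notin(0,8)$, with
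$$DZ=g(t)\,(U-U_0-b).\tag{2.11}$$
Take the Fourier transform in $s$. For a right-hand side $e^{a\sigma s}F(t)$, the solvability condition is $\int F(t)e^{-ia\sigma t}dt=0$. We have
$$\hat g(\sigma):=\int g(t)e^{-ia\sigma t}dt=\mathrm{const}\cdot\frac{1-e^{-2\pi i\sigma}}{\prod_{j=-5}^5(\sigma-j)} .$$
So the condition for (2.11) reads
$$\hat b=\sum_{k\ne0}\frac{\hat g(\sigma-4k)}{\hat g(\sigma)}\cdot\frac{\hat\nu_k}{a(\sigma-4k)},$$
which is the definition of $b$. The transform of $Z$ decays rapidly, as one sees by integrating in $t$ from the end for which the exponential factor decreases. This proves the claim.

Now set
$$\tilde U=\Phi(t)U(s,t)+\Phi(\ell-t)U(s,t-\ell)+\chi U_0+iZ(s,t)-iZ(s,t-\ell+8).$$
Using $\chi'(t)=g(t)-g(t-\ell+8)$ and the periodicity of $U$, we find $D\tilde U=T\nu$. Moreover $\tilde U(s,0)=\tilde U(s,\ell)=U(s,0)$. Thus $2\pi XU$ and $2\pi z\tilde U/\ell$ are vector fields, real on $\mathbb R$, with $\bar\partial$-derivatives $\nu$ and $T\nu$. Their boundary values are related by (2.6). Theorem 2.2 is proved. $\square$

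## 3. Renormalization and real bounds

3.1. *Real bounds.* Fix $\mathcal S$ and a compact interval $\Lambda\subset(8,\infty)$ of exponents which contains $10$. Constants may depend on both.

For small $\eta>0$ put $J_0=(-1-\eta,1+\eta)$. Let $\mathcal E$ be the set of infinitely renormalizable maps with types in $\mathcal S$ and exponent in $\Lambda$ such that $f'(1)\ge1+\eta$ and $\psi=\varphi^{-1}$ extends univalently to $\mathbb C_{J_0}$. This is an *Epstein class*.

Write $f_j=R^jf=\lambda_j^{-1}f^{p_j}(\lambda_j\,\cdot)$. For $1\le i\le p_j$ let
$$\gamma_{j,i}(x)=f^{-(p_j-i)}(\lambda_jx),$$
with the inverse branch taken along the critical orbit. For fixed $j$, the intervals $\gamma_{j,i}[-1,1]$ have disjoint interiors.

We use the real a priori bounds in the following standard form. They do not depend on the parity of the exponent; see [S], [MvS, Ch. VI], [LS], [Ma], and [dFM] for the passage to complex neighborhoods.

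THEOREM 3.1 (Real bounds). *If $\eta$ is small enough, the following hold.*

(a) *$\mathcal E$ is compact and $R$-invariant, $R$ is continuous on it, and $|\lambda_1|$ is bounded away from $0$ and $1$.*

(b) *For $f\in\mathcal E$ the branches $\gamma_{j,i}$ are defined on $J_0$, and the lengths of $\gamma_{j,i}[-1,1]$ tend to $0$ uniformly as $j\to\infty$.*

(c) *For any infinitely renormalizable map with types in $\mathcal S$ and exponent in $\Lambda$, the renormalizations converge to the set $\mathcal E$ on a fixed complex neighborhood of $[0,1]$. The convergence is uniform over compact families.*

By (c), the towers are exactly the bi-infinite orbits in $\mathcal E$. Being compositions of branches $\pm\psi^{1/\ell}$ with a scaling, the $\gamma_{j,i}$ are univalent on $\mathbb C_{J_0}$. They omit $0$ for $i<p_j$.

LEMMA 3.2. *For $z$ in a fixed small neighborhood of $[-1,1]$, let $\theta_i$ be the angle between $\gamma_{j,i}(z)$ and the real axis. Then $\sum_{i<p_j}\theta_i^2\le Cy^2$.*

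*Proof.* As $\psi$ preserves $\mathbb H$, its Schwarzian derivative is nonnegative, so that of $f$ is at most $-(\ell^2-1)/2x^2$. By the chain rule, the Schwarzian derivative of $\gamma_{j,1}$ on $J_0$ is at least
$$\frac{\ell^2-1}2\sum_{i<p_j}(\gamma_{j,i}'/\gamma_{j,i})^2.$$
It is bounded near $[-1,1]$ by univalence. Now apply Koebe's theorem to $\log\gamma_{j,i}$. $\square$

3.2. *The analytic operator.* Let $\mathcal N_r$ be the $r$-neighborhood of $[0,1]$. Let $\mathcal B$ be the Banach space of bounded symmetric holomorphic functions $h$ on $\mathcal N_r$ with $h(1)=0$. We regard the $\varphi$'s as points of the affine space $1+\mathcal B$.

Fix a small $r$, and then a large $k$. The diffeomorphism of $R^kf$ is
$$X\mapsto\lambda_k^{-1}f^{p_k-1}\big(\varphi(|\lambda_k|^\ell X)\big).$$
For $f\in\mathcal E$ and $X\in\mathcal N_{3r}$, the intermediate points of this composition avoid $0$ and make small angles with $\mathbb R$. By Theorem 3.1(b) and Koebe's theorem, $\varphi$ is evaluated only on $\mathcal N_{r/2}$. These conditions are open, and $\lambda_k$ is a repelling periodic point.

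Hence $R^k$ extends to a uniform neighborhood of $\mathcal E$, analytically in $(\varphi,\ell)$, with values bounded on $\mathcal N_{2r}$. The extension is still a renormalization with the same types. Its derivatives send the unit ball of $\mathcal B$ into a fixed compact set. **Until Section 6 we write $R$ for this iterate** and renumber the levels accordingly.

Choose a rectangle $\Omega=\{|\operatorname{Re}z|<1-\eta_1,\ |\operatorname{Im}z|<\eta_2\}$ such that every $f\in\mathcal E$ maps $\overline\Omega\cap\mathbb R$ into $\Omega$. Taking $k$ large and then $\eta_2$ small, we may assume that the $\gamma_{1,i}$ contract $\overline\Omega$ by a factor at least $2$ and map it onto disjoint subsets of $\Omega$. Each $\gamma_{j+1,i'}$ has the form
$$\gamma_{j+1,i'}=\gamma_{j,i}\circ\kappa,\tag{3.1}$$
where $\kappa$ is one of the first-level branches of $f_j$.

## 4. Infinitesimal rigidity of towers

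A *tangent orbit* over $(f_j)$ is a sequence $h_j\in\mathcal B$ with $h_{j+1}=DR(f_j)h_j$.

THEOREM 4.1. (I) *A bounded bi-infinite tangent orbit over a tower is zero.*

(II) *Let $f_0\in\mathcal E$, and let $\varphi_0$ and $h_0$ be affine. If the forward tangent orbit of $h_0$ is bounded, then $h_0=0$.*

We treat both cases together, assuming $\|h_j\|\le1$. All the $h_j$ then lie in a fixed compact set. We work in the plane of $f=f_0$. In case (I), no constant will depend on which level is called level $0$.

4.1. *The velocity field.* Let $P$ be the closure of the critical orbit, and let $v(f^n0)$ be the derivative of $f^n0$ in the direction $h_0$. Then
$$v(0)=0,\qquad v(fx)=f'(x)v(x)+h_0(|x|^\ell).\tag{4.1}$$
The analogous field $v_j$ of $(f_j,h_j)$ differs from $\lambda_j^{-1}v(\lambda_j\,\cdot)$ by a linear field. We note that
$$v_j\text{ is affine only if }h_j=0.\tag{4.2}$$
Indeed, if $v_j=\alpha x$, then (4.1) and analyticity give $h_j(|x|^\ell)=\alpha(f_j-xf_j')$. At $x=1$ this forces $\alpha=0$.

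LEMMA 4.2. *The field $v$ extends to a continuous field $V$ supported in $\Omega$, such that $\mu^0=\bar\partial V$ is bounded and*
$$|\mu^0|^2\le C\sum_{j\ge0}\|h_j\|^2\sum_i\big|\operatorname{Im}\gamma_{j,i}^{-1}\big|^{6}\,\mathbf 1_{A_{j,i}},$$
*where the sets $A_{j,i}\subset\gamma_{j,i}(\Omega)$ are pairwise disjoint.*

*Proof.* For a first-level branch $\kappa$ of $f_j$, let $\dot\kappa$ be its derivative in the direction $h_j$. Using almost analytic cut-off functions, choose a smooth symmetric field $Y_j$ supported in $\Omega$ and equal to $\dot\kappa\circ\kappa^{-1}$ on each $\kappa(\overline\Omega)$, with
$$|Y_j|\le C\|h_j\|,\qquad|\bar\partial Y_j|\le C\|h_j\|y^6.$$
Put $V=\sum_{j,i}(\gamma_{j,i})_*Y_j$. The series converges uniformly, and the $\bar\partial$-derivatives of its terms have disjoint supports.

By (3.1), the sum over the levels less than $j$ equals $\dot\gamma_{j,i}\circ\gamma_{j,i}^{-1}$ on $\gamma_{j,i}(\Omega)$. In particular $V(0)=0$. Differentiating $f^n0=\gamma_{j,n}(f_j0)$ and letting $j\to\infty$ gives $V=v$ on the rest of the orbit. $\square$

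4.2. *An invariant differential.* Let $\psi_*\mu$ be the push-forward of $\mu$, extended by zero outside $\psi(\mathbb H)$. Put
$$\mathcal T\mu=T\psi_*\mu,\qquad Lw=\psi^*L_0w,\qquad e(w)=\int w-\int Lw .$$
By Lemma 2.1 and Theorem 2.2, the sub-Markov kernel $L$ preserves tameness, and
$$\int w|\mathcal T\mu|^2\le\int(Lw)|\mu|^2.\tag{4.3}$$

In case (II) let $M=P$ and $\xi=0$.

In case (I), choose a symmetric open interval $J\subset J_0$, slightly larger than $[-1,1]$, such that $|x|^\ell\in\psi(J)$ implies $x\in J$. This is possible since $1$ is repelling. Let $M=P\cup(\mathbb R\setminus J)$. Cut off $-h_0/\varphi'$ outside a small neighborhood of $[0,1]$, to obtain a field $\Xi$ which vanishes on $\mathbb R\setminus\psi(J)$. We can arrange that $\xi=\bar\partial\Xi$ vanishes on a fixed neighborhood of $[0,1]$ and that $|\xi|\le C\|h_0\|y^6$.

In both cases let
$$A\mu=T(\psi_*\mu+\xi).$$

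LEMMA 4.3. *If $\mu-\mu^0$ is trivial on $M$, then so is $A\mu-\mu^0$. For tame $w$ and $\nu=\psi_*\mu+\xi$,*
$$\int w|A\mu|^2\le\int(Lw)|\mu|^2+Ce(w)\|h_0\|\big(N(\mu)+\|h_0\|\big)-\frac17\int\bar w\operatorname{Var}\nu .\tag{4.4}$$
*Consequently $N(A\mu)\le\max(N(\mu),C'\|h_0\|)$.*

*Proof.* The boundary field of $\psi_*\mu^0+\xi$ is $W=\psi_*V+\Xi$, where in case (II) $\Xi$ is the affine field $-h_0/\varphi'$. By (4.1), $W(0)=0$ and the pull-back (2.6) of $W$ equals $V$ on $P$. In case (I) both fields vanish off $J$. So $A\mu^0-\mu^0$ is trivial on $M$.

If $\mu$ is trivial on $M$, then $\psi_*\mu$ is trivial on $\psi(P)\cup(\mathbb R\setminus\psi(J))$ in case (I), and on $\psi(P)$ in case (II). To see this, pull back the test differentials by $\psi$ and use §2.2. Since $0\in\psi(P)$, (2.6) shows that $\mathcal T\mu$ is trivial on $M$. This proves the first assertion.

In case (II), (4.4) is (2.5). In case (I), $\psi$ is a rescaling of the composition of $\psi_{-1}$ with an inverse branch of a positive iterate of $f_{-1}$. That branch takes values within the angle $\pi/\ell$ of the real axis. So $\psi(\mathbb H)$ omits the rescaled $\psi_{-1}$-image of the disk $|z-i|<1/2$. This image has definite size and position by compactness.

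By (2.1), $L_0w\le Ce(w)y^{-6}$ on the support of $\xi$, so that $|\xi|\,L_0w\le Ce(w)\|h_0\|$. Expanding $|\nu|^2$ in (2.5) gives (4.4). Finally, if $w$ has mass $1$, the first term on the right of (4.4) is at most $(1-e(w))N(\mu)^2$. The last assertion follows. $\square$

For large $C$, the differentials with $N(\mu)\le C$ and $\mu-\mu^0$ trivial on $M$ form a convex set, weakly compact in $L^2_{\rm loc}(\mathbb H)$. The affine map $A$ preserves it, and is weakly continuous on it by (4.3). So it has a fixed point
$$\mu=A\mu=T\nu,\qquad \nu=\psi_*\mu+\xi .$$

4.3. *Strict contraction.* Let $s_j$ be the $s$-coordinate of the half-circle $|z|=|\lambda_j|$.

LEMMA 4.4. *For every $\varepsilon>0$ there is $K$ such that $\|h_j\|\ge\varepsilon$ implies*
$$\int_{|s-s_j|\le K}\operatorname{Var}\nu\,ds\ge1/K .$$

*Proof.* We first show that $\mu$ is almost invariant near the real line. For small $t$, the functions $1-\Phi(t)$, $\Phi(\ell-t)$, $\chi$ and $\chi'$ are $O(t^{10})$. The functions $\nu,\nu_0,b$ have bounded $L^2$-norms on unit squares in $(s,t)$, and a hyperbolic unit ball at height $t$ has area of order $t^2$. So (2.4) shows that $\mu-f^*\mu$ has root mean square $O(\theta^9)$ on such a ball, if the ball is close to $[-1,1]$ and is seen from $0$ at a small angle $\theta$.

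Let $\mu^{(j)}$ be $\mu$ rescaled by $\lambda_j$. Fix $x_0\in(0,1)$, and let $B$ be the hyperbolic unit ball about $x_0+iy$, with $y$ small. Sum the last estimate along $p_j$ iterates of $\lambda_jB$. Koebe's theorem and Lemma 3.2 give
$$\Big(\frac1{|B|}\int_B\big|\mu^{(j)}-f_j^*\mu^{(j)}\big|^2\Big)^{1/2}\le C(x_0)\,y^9.\tag{4.5}$$

Suppose the lemma fails. Rescale a sequence of counterexamples and pass to a limit, weak for the differentials. We obtain $f_\infty\in\mathcal E$, $h_\infty\ne0$ and $\mu_\infty=T\nu_\infty$ with $\operatorname{Var}\nu_\infty\equiv0$. Estimate (4.5) persists, and $V_{\mu_\infty}=v_\infty$ on the critical orbit, modulo affine fields. By (2.4),
$$\mu_\infty=\alpha(|z|)\,z/\bar z\quad\text{with real }\alpha\in L^2_{\rm loc}.$$

Multiply $\mu_\infty-f_\infty^*\mu_\infty$ by $\bar z/z$. The imaginary part of the result is
$$-\alpha(|f_\infty(z)|)\,\sin\Big(2\arg\frac{f_\infty(z)}{zf_\infty'(z)}\Big).$$
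The function $f_\infty/(zf_\infty')$ is not constant, since $f_\infty$ vanishes somewhere in $(0,1)$. So for $x_0$ outside a discrete set, the sine has order $y$ on $B$. By (4.5) and Lebesgue's differentiation theorem, $\alpha(|f_\infty(x_0)|)=0$ for almost every $x_0$. Hence $\alpha=0$ on $(0,1)$.

The boundary field of $\mu_\infty$ is $xu(|x|)$, where $ru'(r)=2\alpha(r)$. It is therefore linear on $(-1,1)$, contrary to (4.2). $\square$

4.4. *Transport of mass.* Put $d_j(w)=|\lambda_j|^2w(i|\lambda_j|)$, with the density taken in the coordinate $z$.

LEMMA 4.5. *For tame $w$,*
$$\int_{\gamma_{j,i}(\Omega)}\big|\operatorname{Im}\gamma_{j,i}^{-1}\big|^6\,w\le C\,d_j(L^{p_j-i}w),\tag{4.6}$$
$$\int_{\lambda_j\Omega}L^{p_j}w\ge\int_{\lambda_j\Omega}w-C\,d_j(w).\tag{4.7}$$

*Proof.* Near $[-1,1]$, the kernel $L$ sends a point at a small angle $\theta$ to its $f$-image with probability $1-O(\theta^{11})$. By Lemma 3.2, for $z\in\Omega$ the point $\gamma_{j,i}(z)$ reaches $\lambda_jz$ in $p_j-i$ steps with probability $1-O(y^{11})$.

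The weight $\gamma_{j,i}^*w$ is tame. By (2.1), the left side of (4.6) is at most a constant times the mass of $\gamma_{j,i}(B)$, where $B\subset\Omega$ is a fixed small ball at small height. At least half of this mass reaches $\lambda_jB$. This gives (4.6).

For (4.7), start at $\lambda_jz$ with $z\in\Omega$. We claim that the probability of not being in $\lambda_j\Omega$ after $p_j$ steps is $O(y^{11})$. We may assume that $y$ is small. Let $X$ be the outcome of the first application of $L_0$.

With probability $1-O((y/|z|)^{11})$ we have $X=\psi\gamma_{j,1}(z')$ with $z'=f_j(z)\in\Omega$ and $|\operatorname{Im}z'|=O(y)$. The rest of the cycle is then followed with probability $1-O(y^{11})$.

The exceptional event has probability $O(y^{11})$ unless $|z|$ is small. In that case we use that $|X|=|\lambda_jz|^\ell$ always. So again $X=\psi\gamma_{j,1}(z')$, now with $z'\in\Omega$ at distance $O(|z|)$ from $f_j(0)$. The rest of the cycle fails with probability $O(|z|^{11})$, and the product of the two probabilities is $O(y^{11})$.

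This proves the claim. Integrate it against $w$ and use (2.1). $\square$

4.5. *Proof of Theorem* 4.1. Let $w$ be tame of mass $1$. Put
$$w_n=L^nw,\qquad G_j=\sum_{n\ge0}d_j(w_n),\qquad E=\sum_{n\ge0}e(w_n)\le1.$$

*Step 1.* Apply (4.4) to the fixed point $\mu$ and to each $w_n$, and add. The sum telescopes, so
$$\sum_n\int\bar w_n\operatorname{Var}\nu\le C.$$
Since $\ell>8$, the Harnack inequality gives $\bar w_n\ge c_Kd_j(w_n)$ for $|s-s_j|\le K$, with $c_K>0$. These windows have bounded overlap. By Lemma 4.4,
$$\sum_{j:\ \|h_j\|\ge\varepsilon}G_j\le C(\varepsilon).\tag{4.8}$$

*Step 2.* By (4.3), Lemma 4.2 and (4.6),
$$\int w|\mathcal T^n\mu^0|^2\le\int w_n|\mu^0|^2\le C\varepsilon^2+C\sum_{j:\ \|h_j\|\ge\varepsilon}\ \sum_{n'\ge n}d_j(w_{n'}).$$
The last term is a tail of the convergent series (4.8). Hence $\mathcal T^n\mu^0\to0$ in $L^2(w)$.

*Step 3.* By Lemma 4.3, $A^n\mu^0=\mathcal T^n\mu^0+A^n0$ differs from $\mu^0$ by a differential trivial on $P$. Also $N(A^n0)\le C\|h_0\|$, and iterating (4.4) gives
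$$\int w|A^n0|^2\le C\|h_0\|^2E.$$
Let $q$ be a real differential with three simple poles in $P$ and $\int|q|=1$, and take $w=|q|$. Step 2 and the Cauchy–Schwarz inequality yield
$$\Big|\operatorname{Re}\int\mu^0q\Big|^2\le C\|h_0\|^2E.\tag{4.9}$$
In case (II) no mass is lost, so $E=0$. Thus $v$ is affine, and $h_0=0$ by (4.2).

*Step 4.* In case (I), suppose that the tangent orbit is nonzero at some level. By (4.2), the velocity field of that level is not affine on some three points of its critical orbit. Fix these points, and renumber the tower so that this level is $m$, with $m\geq0$ arbitrary. Let $q$ have its poles at the $\lambda_m$-multiples of the three points.

By (2.3), the left side of (4.9) is a positive number independent of $m$. So there is $\varepsilon>0$, independent of $m$, such that $E\ge\varepsilon$ and $\|h_0\|\ge\varepsilon$. As $m$ is arbitrary, $\|h_j\|\ge\varepsilon$ at all levels $j\le m$.

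The weight $w=|q|$ is a fixed weight rescaled by $\lambda_m$. So its mass outside $\lambda_j\Omega$ is less than $\varepsilon/2$ for $0\le j\le m-m_0$, with $m_0$ independent of $m$. Iterating (4.7), we get
$$1-E\ge1-\varepsilon/2-CG_j .$$
Thus $G_j\ge\varepsilon/2C$ for all these $j$. For large $m$ this contradicts (4.8). $\square$

## 5. Hyperbolicity of the renormalization

5.1. *Shadowing.* For a sequence $(f_n)$ in $\mathcal E$ with a common exponent, define an operator on $\ell^\infty(\mathbb Z,\mathcal B)$ by
$$(\mathcal Dh)_n=h_{n+1}-DR(f_n)h_n .$$

LEMMA 5.1. *There are $\varepsilon_0>0$ and $K$ such that $\|h\|\le K\|\mathcal Dh\|$ whenever $\sup_n\|Rf_n-f_{n+1}\|\le\varepsilon_0$.*

*Proof.* Otherwise take counterexamples with $\varepsilon_0\to0$, $\|h\|=1$ and $\|\mathcal Dh\|\to0$. Shift them so that $\|h_0\|\ge1/2$. By compactness of $\mathcal E$ and of the derivatives, a subsequence converges at each $n$. The limit is a nonzero bounded tangent orbit over a tower, contrary to Theorem 4.1. $\square$

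If $(f_n)$ is periodic, then on sequences of the same period $\mathcal D$ is an invertible operator plus a compact one. By Lemma 5.1 it is invertible, and $\|\mathcal D^{-1}\|\le K$. The implicit function theorem gives two facts, with constants independent of the period:

- every periodic $\varepsilon$-pseudo-orbit in $\mathcal E$, with $\varepsilon$ small, is within $C\varepsilon$ of a periodic tower;
- a periodic tower has a locally unique continuation in $\ell$, which is $C$-Lipschitz in the sup-norm.

The periodic orbits so obtained lie in $\mathcal E$ by Theorem 3.1(c).

Applied to the difference of two towers, Lemma 5.1 also gives *expansivity*. There is $\varepsilon_1>0$ such that two towers with the same exponent and types coincide if they are $\varepsilon_1$-close at all levels.

5.2. *Continuation in the exponent.* We use the following known result for the even exponent $10$ ([S], [McM], [L1, §1.5]; see [GY] for the space of maps $\varphi(|x|^\ell)$):

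*Each periodic sequence of types is realized by exactly one periodic orbit of renormalization, and this orbit is hyperbolic with one unstable direction.*

The number of unstable directions does not depend on the normalization. Nor does it depend on the neighborhood used to define $\mathcal B$, because iterates of $DR$ enlarge the domain of an eigenvector.

Fix a periodic sequence of types and a multiple of its period. By §5.1 and compactness, the corresponding periodic towers form a finite covering of $\Lambda$. It has one sheet over $10$, hence one sheet everywhere.

By Theorem 4.1, the derivative along such an orbit never has an eigenvalue on the unit circle. Since this derivative is compact, the orbit is hyperbolic with exactly one unstable direction for every $\ell\in\Lambda$.

5.3. *Proof of* (i). Call $\ell$ *good* if the periodic towers converge whenever their sequences of types converge. The exponent $10$ is good, since by [S], [McM] its towers are determined by their types.

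Let $\ell$ be good and $2C|\ell'-\ell|<\varepsilon_1$. By the Lipschitz continuation, two limit towers at $\ell'$ with the same types are $\varepsilon_1$-close at all levels. By expansivity they coincide. Hence all of $\Lambda$ is good. Thus for each $\ell$, the closure $\mathcal X$ of the set of periodic towers is identified with $\mathcal S^{\mathbb Z}$.

It remains to show that every tower lies in $\mathcal X$. A recurrent tower does, by shadowing. The $\alpha$- and $\omega$-limit sets of an arbitrary tower contain recurrent towers. So it comes arbitrarily close to $\mathcal X$ in the remote past and in the remote future.

Since the shift is transitive, a long central segment of the tower can be completed by an orbit segment in $\mathcal X$ to a periodic $\varepsilon$-pseudo-orbit, with $\varepsilon$ arbitrarily small. By shadowing, the tower lies in $\mathcal X$.

5.4. *Proof of* (ii) *and* (iii). Over a periodic tower, $\mathcal D$ is invertible on all of $\ell^\infty$ by hyperbolicity, and $\|\mathcal D^{-1}\|\le K$. Given any tower and any bounded right-hand side, solve the equation over approximating periodic towers and pass to a limit as in Lemma 5.1. Thus $\mathcal D$ is invertible over every tower, with the same bound.

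Invertibility of $\mathcal D$ is equivalent to an exponential dichotomy, whose constants depend only on $K$ and $\sup\|DR\|$ [H, Theorem 7.6.5]. The projections vary continuously with the tower. So the unstable one has rank $1$, as it does over periodic towers. This proves (ii).

Let $f$ be as in (iii). By Theorem 3.1(c), every limit of shifts of the sequence $(R^nf)$ is a tower. It has the same types as the corresponding limit of shifts of $(f_n)$. By (i), $u_n=R^nf-f_n\to0$. Since
$$u_{n+1}=DR(f_n)u_n+O(\|u_n\|^2),$$
the dichotomy makes the convergence exponential, at a uniform rate. Applying this to the first $k$ renormalizations of $f$ removes the passage to an iterate. The Hyperbolicity Theorem is proved. $\square$

## 6. Universality

After normalization, the maps $F_c=|x|^\ell+c$ have affine $\varphi$, and $\partial_c$ is a nonzero affine vector. By Theorem 4.1(II), its forward orbit is unbounded at any infinitely renormalizable parameter of bounded type. This is the asserted transversality.

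Now let $\mathcal S=\{\tau\}$, where $\tau$ has period $p$, and let $R$ again denote a single renormalization. By [Sm, Theorem 1.3], positive transversality holds at all superattracting parameters of $F_c$. Hence the kneading sequence is monotone in $c$, and each superattracting combinatorics occurs once. In particular, the $c_n$ decrease to an infinitely renormalizable parameter $c_*$.

Let $\Delta$ be the unstable eigenvalue of $R^k$ at the fixed point. By transversality and linearization along the unstable curve, for small $|s|$ we have, uniformly,
$$R^{kn}F_{c_*+s\Delta^{-n}}\longrightarrow u(s),\tag{6.1}$$
where $u$ is a regular analytic parametrization of that curve.

For $s\ne0$, the map $u(s)$ is not infinitely $\tau$-renormalizable, by uniqueness of the tower. So its kneading sequence lies strictly on one side of that of the fixed point. Renormalization preserves the kneading order, so (6.1) forces $\Delta>0$.

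Fix a small $s_0>0$. For all large $m$, the maps near $u(s_0)$ are not $m$ times $\tau$-renormalizable. By monotonicity, the numbers
$$s_n=(c_{kn+m}-c_*)\Delta^n$$
then lie in $(0,s_0)$ for large $n$. At each of their limit points, $u(s)$ has a periodic critical point, so $0$ is not a limit point.

Suppose there are two limit points, and let $s$ lie between them. The parameter $c_*+s\Delta^{-n}$ lies infinitely often on each side of $c_{kn+m}$. The first $p^m$ kneading symbols of the maps on the left of (6.1) differ on the two sides. Hence $u(s)^i(0)=0$ for some $1\le i\le p^m$. This cannot hold on an interval of values of $s$, because these functions are analytic and do not vanish at $s=0$.

So $(c_n-c_*)\Delta^{n/k}$ has a positive limit along each residue class modulo $k$. The same holds with $k+1$ in place of $k$. Comparing the two statements, we see that $(c_n-c_*)/(c_{n+1}-c_*)$ converges, necessarily to $\delta=\Delta^{1/k}$. Hence the limits along all residue classes agree, and $c_n-c_*\sim\mathrm{const}\cdot\delta^{-n}$. $\square$
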